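\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\BP}{\mathit{BP}}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\res}{\mathrm{res}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\numberwithin{equation}{section}

\begin{document}

\title[Exponential torsion in $\pi^s_*(\CP^\infty)$ and $K_*(\Sph)$]{Exponential torsion in the stable homotopy of $\CP^\infty$ and in the algebraic $K$-theory of the sphere}
\author{Claude}
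\date{Autonomous unpublished manuscript}
\keywords{cobordism of immersions, torsion exponent, $e$-invariant, Adams--Novikov spectral sequence, algebraic $K$-theory of the sphere}

\begin{abstract}
We determine the order of growth of the $p$-torsion exponent of the finite groups $\pi^s_{2d-1}(\CP^\infty)$, the cobordism groups of odd-dimensional oriented manifolds immersed in codimension two.
For every prime $p$ these groups contain elements of order $p^{d/(p^2-1)-o(d)}$, so their exponent grows exponentially in $d$.
For the stable homotopy groups of spheres the growth is subexponential, by a theorem of R.~Burklund.
We in fact obtain independent cyclic subgroups of orders $p^{d/(p^{h-1}(p^2-1))-o(d)}$ for $h=1,2,\dotsc$.
The same torsion occurs in the homotopy of the plus construction of the stable mapping class group and, for odd $p$, in the algebraic $K$-theory of the sphere spectrum and in pseudoisotopy spaces of discs.
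The classes are constructed from a residue on the universal $p$-typical formal group and are realized by means of the nilpotence theorem.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}
The cobordism classes of immersions of closed oriented $n$-manifolds in $\R^{n+2}$ form a group, which is isomorphic to the stable homotopy group $\pi^s_{n+2}(\CP^\infty)$ (see \cite{Wells}).
It is finite when $n$ is odd.
Up to contributions from the stable stems, the groups $\pi^s_*(\CP^\infty)$ are also the homotopy groups of the plus construction $B\Gamma_\infty^+$ of the stable mapping class group \cite{MW}.
Their torsion is one of the constituents of the torsion in the algebraic $K$-theory $K_*(\Sph)$ of the sphere spectrum \cite{Rognes,BM}.

This torsion has been computed in low degrees by Liulevicius \cite{Liulevicius}, Mosher \cite{Mosher}, Knapp \cite{Knapp} and Rognes \cite{Rognes}.
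At odd primes the calculations soon give only the orders of the groups and not their structure; see the summary in \cite{BM}.
The $\mathrm{Im}(J)$-theory of $\CP^\infty$, studied by Knapp and by Crabb and Knapp \cite{Knapp,CK}, is accessible in all degrees and is large, but one does not know in general which of its elements come from stable homotopy.

A basic problem in high degrees is how fast the $p$-torsion exponent grows.
Mathew's bound on the kernel of the Hurewicz map \cite{Mathew16} shows that it is at most exponential in the degree, and the image of $J$ supplies elements whose order is linear in the degree (see \S\ref{s:example}).
For the sphere there was a gap of the same kind, and Burklund \cite{Burklund} proved that the growth is subexponential.
To our knowledge it has remained open whether this is also true for $\CP^\infty$ and for $K(\Sph)$.

We show that it is not.
By Theorem~\ref{thm:main}, the group $\pi^s_{2d-1}(\CP^\infty)$ contains an element of order $p^{d/(p^2-1)-o(d)}$, and this is the first of a sequence of independent elements of exponentially large order.
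For $p=2$ the orders are roughly $2^{d/3},2^{d/6},2^{d/12},\dotsc$.
Hence the logarithm of the exponent lies between two positive multiples of $d$ (Corollary~\ref{cor:growth}).
We do not determine the best constant.
In Theorem~\ref{thm:applications} we transfer the result to $B\Gamma^+_\infty$, to $K(\Sph)$ and to pseudoisotopy spaces, and in Theorem~\ref{thm:Lie} to classifying spaces of compact Lie groups.

The proof has an algebraic and a topological part.
On a formal group of height one we differentiate a function $d$ times by the invariant derivation and sum the result over the $p^h$-torsion points.
This functional does not depend on the coordinate, but its coefficients have poles along $v_1=0$.
Writing it as a residue, we find that the polar part is divisible by a very high power of $p$ (Proposition~\ref{prop:approx}).
The regular part is therefore primitive in $\BP_*(\CP^\infty)$ modulo that power.
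The estimate expresses the overconvergence of the canonical subgroups of Lubin and Katz \cite{Katz73}, and is related to Katz's divisibility results for the powers of an invariant derivation \cite{Katz81}; our proof is direct.
We then show that a small multiple of any primitive class is spherical (Proposition~\ref{prop:realize}).
This step adapts the method of \cite{Burklund}, which combines Adams operations with the Hopkins--Smith form of the nilpotence theorem.

The invariants and the theorems are stated in \S\ref{s:results}, and \S\ref{s:example} evaluates the invariants on the image of $J$.
The facts about $\BP$ that we need are collected in \S\ref{s:review}.
Theorem~\ref{thm:main} is proved in \S\ref{s:main}, and Theorems~\ref{thm:applications} and \ref{thm:Lie} in \S\ref{s:applications}.

\section{Notations and results}\label{s:results}
Fix a prime $p$.
All asymptotic statements refer to $d\to\infty$ with $p$ fixed.
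We write $\nu$ for the $p$-adic valuation with $\nu(p)=1$, and put $\Z/p^\infty:=\Q/\Z_{(p)}$.
For a finitely generated abelian group $A$, let $\tors_p(A)$ be the least $k$ such that $p^k$ annihilates the $p$-torsion of $A$.
Stable homotopy groups and generalized homology groups of spaces are reduced.

Let $X$ be a connected space of finite type with $H_{2d-1}(X;\Q)=0$.
There is an exact sequence
\begin{equation}\label{eq:Bockstein}
 \pi^s_{2d}(X)\otimes\Q\to\pi^s_{2d}(X;\Z/p^\infty)\xrightarrow{\ \partial\ }\pi^s_{2d-1}(X)_{(p)}\to 0.
\end{equation}
A class $\xi\in\widetilde{KU}{}^0(X)$ pairs with $\gamma\in\pi^s_{2d}(X;\Z/p^\infty)$ to give
\[
 \pair{\xi}{\gamma}\in\pi_{2d}(KU;\Z/p^\infty)=\Z/p^\infty.
\]
If $\gamma$ comes from $\pi^s_{2d}(X)\otimes\Q$, this is the evaluation of $\mathrm{ch}_d(\xi)$.
Since $\mathrm{ch}_d(\psi^p\xi)=p^d\mathrm{ch}_d(\xi)$, the following variant of Adams' $e$-invariant \cite{Adams} is well defined.

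\begin{definition}\label{def:e}
Define $e_\xi\colon\pi^s_{2d-1}(X)_{(p)}\to\Z/p^\infty$ by
\[
 e_\xi(\partial\gamma):=\pair{\psi^p\xi-p^d\xi}{\gamma}.
\]
When $X=\CP^\infty$ with its Hopf line bundle $L$, we write $e_h$ ($h\ge1$) for the invariant given by $\xi=L^{p^{h-1}}-1$.
\end{definition}

For $h\ge1$ put
\[
 \kappa_h:=\frac{1}{p^{h-1}(p^2-1)}.
\]

\begin{definition}\label{def:large}
A sequence $(A_d)$ of abelian groups is \emph{large at $p$} if, for some function $\sigma(d)=o(d)$, each $A_d$ has a subgroup isomorphic to
\[
 \bigoplus_{h\ge1}\Z/p^{t_h},\qquad t_h:=\max\{0,\lfloor\kappa_hd-h-\sigma(d)\rfloor\}.
\]
\end{definition}

\begin{theorem}\label{thm:main}
There is a function $\sigma(d)=o(d)$ with the following property.
For all $d,h\ge1$ there exists $\alpha_h\in\pi^s_{2d-1}(\CP^\infty)_{(p)}$ such that
\begin{enumerate}[(i)]
\item
 $e_k(\alpha_h)=0$ for $k\ne h$, and
\item
 the order of $e_h(\alpha_h)$ is at least $p^{\kappa_hd-h-\sigma(d)}$.
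\end{enumerate}
In particular, the sequence $\pi^s_{2d-1}(\CP^\infty)$ is large at $p$.
\end{theorem}

The last assertion follows from (i) and (ii), because a subquotient of a finite abelian group is isomorphic to a subgroup.

\begin{corollary}\label{cor:growth}
We have
\[
 \frac{d}{p^2-1}-o(d)\le\tors_p\bigl(\pi^s_{2d-1}(\CP^\infty)\bigr)\le\frac{d}{p-1}+O(1)
\]
and
\begin{equation}\label{eq:order}
 \nu\bigl(\#\pi^s_{2d-1}(\CP^\infty)\bigr)\ge\frac{p}{p+1}\cdot\frac{d}{(p-1)^2}-o(d).
\end{equation}
\end{corollary}

The first lower bound is the case $h=1$ of Theorem~\ref{thm:main}.
For \eqref{eq:order}, add up the $t_h$ with $h\le h_0$, and let $h_0\to\infty$ after $d\to\infty$.
The upper bound is due to Mathew \cite{Mathew16}, who showed that for any connective spectrum the kernel of the Hurewicz map in degree $n$ is $p$-locally annihilated by $p^{n/(2p-2)+O(1)}$.

\begin{remark}\label{rem:J}
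For odd $p$, no argument using only the invariants $e_h$ can improve \eqref{eq:order} by more than the factor $(p+1)/p$.
Let $\Lambda_n$ be the $\Z_{(p)}$-span of the polynomials $\binom{j}{1},\dotsc,\binom{j}{n}$ in a variable $j$, and let $u$ be a primitive root modulo $p^2$.
Define $T\colon\Lambda_d\to\Lambda_{d-1}$ by $(T\eta)(j)=\eta(uj)-u^d\eta(j)$.
The function $j\mapsto\pair{L^j-1}{\gamma}$ lies in $\Lambda_d\otimes\Z/p^\infty$, and it is annihilated by $T$ since $\psi^u$ is a stable operation at $p$.
Hence all the $e_h$ factor through the quotient of $\ker(T\otimes\Z/p^\infty)$ by the rational multiples of $j^d$, which is isomorphic to $\mathrm{coker}\,T$.
Now $\ker T=\Z_{(p)}j^d$, and $\Lambda_d/(\Lambda_{d-1}+\ker T)\cong\Z_{(p)}/d!$.
Therefore
\[
 \nu(\#\,\mathrm{coker}\,T)=\sum_{i=1}^{d-1}\nu(u^i-u^d)-\nu(d!)=\frac{d}{(p-1)^2}+O(\log d).
\]
\end{remark}

Let $\mathcal{P}(*)=\mathrm{colim}_N\,P(D^N)$ be the stable smooth pseudoisotopy space of a point.
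By \cite{Igusa}, $\pi_k\mathcal{P}(*)\cong\pi_kP(D^N)$ when $N$ is large compared with $k$.

\begin{theorem}\label{thm:applications}
The sequence $\pi_{2d-1}(B\Gamma^+_\infty)$ is large at every prime.
The sequences $K_{2d}(\Sph)$ and $\pi_{2d-2}\mathcal{P}(*)$ are large at every odd prime.
\end{theorem}

\begin{theorem}\label{thm:Lie}
Let $G$ be a compact Lie group of positive dimension.
There are $c>0$ and an integer $M\ge1$ such that $\tors_p(\pi^s_{2d-1}(BG))\ge cd$ for all sufficiently large multiples $d$ of $M$.
\end{theorem}

\begin{remark}
The proof gives $\sigma(d)=3m(2d)+\log_pd+3$, where $m$ is the function in Theorem~\ref{thm:HS} below.
Any explicit bound for $m$ thus makes Theorem~\ref{thm:main} explicit.
We do not know whether the constant $1/(p^2-1)$ in Corollary~\ref{cor:growth} is optimal, and we make no claim about the torsion in $\pi^s_{2d}(\CP^\infty)$.
\end{remark}

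\section{Example}\label{s:example}
We evaluate $e_1$ on the bottom cell $i\colon S^2\to\CP^\infty$.
Let $d\ge2$ and $\alpha\in\pi^s_{2d-1}(S^2)_{(p)}=(\pi^s_{2d-3})_{(p)}$.
Then $\alpha=\partial\gamma$ for a unique $\gamma$, and $\pair{i^*(L-1)}{\gamma}$ is, up to sign, the complex $e$-invariant $e_{\mathbb{C}}(\alpha)$.
On $S^2$ we have $L^j-1=j(L-1)$, so
\[
 e_1(i_*\alpha)=\pm(p-p^d)\,e_{\mathbb{C}}(\alpha).
\]
For $p=2$ and $d=3$, the Hopf map in $\pi^s_3$ has $e_{\mathbb{C}}=\pm1/12$, and so $e_1=1/2$.
Thus $e_1$ detects the group $\pi^s_5(\CP^\infty)_{(2)}\cong\Z/2$ of \cite{Liulevicius}.

If $p$ is odd and $p-1$ divides $d-1$, the image of $e_{\mathbb{C}}$ has order $p^{1+\nu(d-1)}$ \cite{Adams}.
The values of $e_1$ on the bottom cell then form a group of order $p^{\nu(d-1)}\le d-1$.
By Theorem~\ref{thm:main}, the values of the same invariant on the whole of $\pi^s_{2d-1}(\CP^\infty)$ form a group of exponentially large order.

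\section{A review of Brown--Peterson homology}\label{s:review}
\subsection{The comodule $\BP_*(\CP^\infty)$}
Our reference for this subsection is \cite[Chapter~4 and Appendix~A2]{Ravenel}.
We have $\BP_*=\Z_{(p)}[v_1,v_2,\dotsc]$, where the $v_n$ are Hazewinkel's generators, of degree $2(p^n-1)$.
The logarithm $\ell(x)=\sum_{n\ge0}\ell_nx^{p^n}$ of the universal $p$-typical formal group law is determined by $\ell_0=1$ and $p\ell_n=\sum_{i<n}\ell_iv_{n-i}^{p^i}$.
Solving the recursion gives
\begin{equation}\label{eq:log}
 \ell(x)=\sum_{m\ge0}\ \sum_{0=n_0<n_1<\dotsb<n_m}p^{-m}\Bigl(\prod_{k=0}^{m-1}v_{n_{k+1}-n_k}^{p^{n_k}}\Bigr)x^{p^{n_m}}.
\end{equation}
This series is homogeneous of degree $-2$ if $x$ has degree $-2$, and $\ell'(x)\in1+x\BP_*[[x]]$.

The ring $\BP_*\BP=\BP_*[t_1,t_2,\dotsc]$ has units $\eta_L,\eta_R$ with $\eta_R(v_1)\equiv\eta_L(v_1)\pmod p$.
It carries the universal strict isomorphism $g(x)\in x+x^2\BP_*\BP[[x]]$, which we normalize by
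\begin{equation}\label{eq:iso}
 (\eta_R\ell)(g(x))=(\eta_L\ell)(x).
\end{equation}
The $\BP_*$-module $\BP_*(\CP^\infty)$ is free on classes $\beta_i$ ($i\ge1$) of degree $2i$, dual to the powers $x^i$ of the orientation.
Its coaction is
\begin{equation}\label{eq:coaction}
 \psi(\beta_i)=\sum_{j=1}^{i}[x^i]\,g(x)^j\otimes\beta_j,
\end{equation}
where $[x^i]$ extracts the coefficient of $x^i$.
An element $a$ of a comodule is \emph{primitive} if $\psi(a)=1\otimes a$.
Given a ring homomorphism $f$ on $\BP_*$, a series $z=\sum_{i\ge1}z_ix^i$ over its target, and $P=\sum_iP_i\beta_i$, we write
\[
 \pair{z}{P}_f:=\sum_iz_if(P_i).
\]
We use the same notation with coefficients in $\Q$ or $\Z/p^\infty$.

Let $f_0\colon\BP_*\to\Z_{(p)}$ send $v_1$ to $1$ and the other $v_n$ to $0$.
It takes $\ell$ to $\sum_nx^{p^n}/p^n=\log E(x)$, where $E(x)\in1+x+x^2\Z_{(p)}[[x]]$ is the Artin--Hasse exponential.
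Suppressing the Bott element, the equation $L=E(x)$ defines a $p$-typical orientation of $KU_{(p)}$, and hence a ring map $\BP\to KU_{(p)}$ inducing $f_0$.
Therefore, if $H$ denotes the $\BP$-Hurewicz map,
\begin{equation}\label{eq:K_pairing}
 \pair{L^j-1}{\gamma}=\pair{E^j-1}{H(\gamma)}_{f_0}\qquad(j\in\Z,\ \gamma\in\pi^s_{2d}(\CP^\infty;\Z/p^\infty)).
\end{equation}

\subsection{Adams operations and nilpotence}
For each unit $q\in\Z_{(p)}$ there is a map of ring spectra $\Psi^q\colon\BP\to\BP$ that acts on $\pi_{2n}\BP$ as multiplication by $q^n$ \cite{Araki}.

Let $\iota\colon I\to\Sph_{(p)}$ be the fiber of the unit $\Sph_{(p)}\to\BP$.
The spectrum $I$ is connective.
The following form of the nilpotence theorem \cite{DHS} is due to Hopkins and Smith.

\begin{theorem}[{\cite{Mathew18}; see also \cite[Appendix~B]{BHS}}]\label{thm:HS}
There is a function $m(n)=o(n)$ with values in the positive integers such that, for every connective $p$-local spectrum $W$, the map
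\[
 \iota^{\wedge m(n)}\wedge1\colon I^{\wedge m(n)}\wedge W\to W
\]
is zero on $\pi_i$ for all $i\le n$.
\end{theorem}

In other words, an element of $\pi_iW$, $i\le n$, of Adams--Novikov filtration at least $m(n)$ is zero.

\section{Proof of Theorem~\ref{thm:main}}\label{s:main}
Fix $d,h\ge1$, and put
\begin{equation}\label{eq:s}
 \mu:=h-\frac{1}{p-1}+\kappa_h,\qquad s:=\nu((d-1)!)+\lfloor\mu d\rfloor.
\end{equation}
Legendre's formula gives $\nu((d-1)!)\ge d/(p-1)-\log_pd-2$, so
\begin{equation}\label{eq:s_bound}
 s\ge hd+\kappa_hd-\log_pd-3.
\end{equation}

\subsection{A sum over torsion points}
Let $\calO$ be the ring of integers of the completed algebraic closure of $\Q_p$.
Call a ring homomorphism $f\colon\BP_*\to\calO$ \emph{ordinary} if $f(v_1)$ is a unit, and let $\ell_f$ be the image of $\ell$ under $f$.
It converges on the maximal ideal of $\calO$.
Fix a rational number $\rho$ with
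\begin{equation}\label{eq:rho}
 \frac{1}{p^h(p-1)}<\rho<\frac{1}{p^{h-1}(p-1)},
\end{equation}
and let $Z_f$ be the finite set of zeros of $\ell_f$ in the disc $B:=\{y\in\calO\mid\nu(y)\ge\rho\}$.
These are the $p^h$-torsion points of the formal group defined by $f$.
Let $D_f:=\ell_f'(x)^{-1}\,d/dx$ be the invariant derivation, and define
\[
 c_f(z):=\sum_{y\in Z_f}(D_f^dz)(y)\qquad(z\in x\calO[[x]]).
\]
The operator $D_f$ preserves $\calO[[x]]$ and lowers the order in $x$ by at most one.
Hence $c_f(\sum_iz_ix^i)=\sum_iz_ic_f(x^i)$.

\begin{lemma}\label{lem:invariance}
\begin{enumerate}[(i)]
\item
 If $f,f'$ are ordinary and $\ell_{f'}\circ\theta=\ell_f$ with $\theta\in x+x^2\calO[[x]]$, then $c_f(z\circ\theta)=c_{f'}(z)$.
\item
 For $j\in\Z$, the number $c_{f_0}(E^j-1)$ equals $p^hj^d$ if $p^h\mid j$, and $0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
The series $\theta$ defines a bijection of $B$ that takes $Z_f$ to $Z_{f'}$, and $D_f(z\circ\theta)=(D_{f'}z)\circ\theta$.
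This proves (i).

The series $E-1$ also defines a bijection of $B$.
The zeros of $\log(1+w)$ in the maximal ideal are the numbers $\zeta-1$ with $\zeta$ a root of unity of $p$-power order, and $\nu(\zeta-1)=1/(p^{k-1}(p-1))$ if $\zeta$ has order $p^k>1$.
By \eqref{eq:rho}, $E$ maps $Z_{f_0}$ bijectively onto the $p^h$-th roots of unity.
Since $D_{f_0}E^j=jE^j$, we get $c_{f_0}(E^j-1)=j^d\sum_{\zeta^{p^h}=1}\zeta^j$, which is (ii).
\end{proof}

\subsection{The polar part}
The next proposition says that, modulo $p^s$, the functional $c_f$ has no pole along $v_1=0$.

\begin{proposition}\label{prop:approx}
There are elements $P_i\in\BP_{2(d-i)}\otimes\Q$ ($i\ge1$) such that
\[
 c_f(x^i)-f(P_i)\in p^s\calO
\]
for every ordinary $f$ and every $i\ge1$.
\end{proposition}

\begin{proof}
Put $R:=\Q[v_1^{\pm1},v_2,v_3,\dotsc]$.
Let
\[
 \lambda:=p^{-h}v_1^{(p^h-1)/(p-1)}x^{p^h}
\]
be the term of \eqref{eq:log} indexed by $0<1<\dotsb<h$, and write $\ell=\lambda(1+U)$.
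Thus $U\in R((x))$ is the sum of all the other terms of \eqref{eq:log}, divided by $\lambda$.
For $i\ge1$ and $k\ge0$ define
\[
 T_{i,k}:=(d-1)!\binom{-d}{k}\,\res\bigl(ix^{i-1}\lambda^{-d}U^k\bigr)\in R,
\]
where $\res$ is the coefficient of $x^{-1}$.
This element is homogeneous of degree $2(d-i)$.
We estimate it by means of two weights on monomials $M=c\,v_1^{a_1}v_2^{a_2}\dotsm x^n$ with $c\in\Q^\times$:
\[
 w'(M):=\nu(c)+n\rho,\qquad w(M):=\nu(c)+a_1\epsilon+nr,
\]
where
\[
 \epsilon:=\frac{1}{p^{h-1}(p+1)},\qquad r:=\frac{1}{p^h(p^2-1)}.
\]
Both are additive under multiplication, and a lower bound for either is preserved when like monomials are collected.

\textbf{Step 1}.
We show that $c_f(x^i)=\sum_kf(T_{i,k})$.
A term of \eqref{eq:log} with $n_m=n$ has $w'=p^n\rho-m$.
Here $m\le n$, with equality only for the sequence $0<1<\dotsb<n$.
By \eqref{eq:rho}, the increments $p^n(p-1)\rho-1$ of the function $n\mapsto p^n\rho-n$ are negative for $n<h$ and positive for $n\ge h$.
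Hence there is $\delta>0$ such that every monomial of $U$ has $w'\ge\delta$.
In particular,
\begin{equation}\label{eq:tail}
 \text{every coefficient of }T_{i,k}\text{ has valuation at least }k\delta-d\,w'(\lambda).
\end{equation}

Let $f$ be ordinary.
On the circle $\nu(x)=\rho$ the series $f(U)$ converges and has valuation at least $\delta$.
So $\ell_f$ has no zero on this circle, and there
\[
 \ell_f^{-d}=f(\lambda)^{-d}\sum_{k\ge0}\binom{-d}{k}f(U)^k.
\]
For a quotient of two series that converge on $B$, whose denominator has no zero on the circle, the coefficient of $x^{-1}$ in the expansion on the circle is the sum of the residues in $B$.
(Weierstrass preparation and division reduce this to partial fractions.)
Apply this to $z'(x)/\ell_f(x)^d$ with $z=x^i$.
At $y\in Z_f$ the function $t=\ell_f(x)$ is a local parameter and $D_f=d/dt$, so the residue of $dz/t^d$ is $(D_f^dz)(y)/(d-1)!$.
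Summing over $y$ gives
\begin{equation}\label{eq:residue}
 c_f(x^i)=\sum_{k\ge0}f(T_{i,k}).
\end{equation}

\textbf{Step 2}.
We show that every monomial of $U$ has $w\ge0$.
The weight $w$ of the term of \eqref{eq:log} indexed by $0=n_0<\dotsb<n_m$ is $r$ plus one contribution for each step from $n=n_k$ to $n'=n_{k+1}$.
If $n'=n+1$, the contribution is
\[
 -1+p^n\epsilon+(p^{n+1}-p^n)r=p^{n-h}-1.
\]
If $n'\ge n+2$, it is
\[
 -1+(p^{n'}-p^n)r\ge-1+p^n(p^2-1)r=p^{n-h}-1.
\]
The number $p^{n-h}-1$ is negative only for $n<h$, and the $n_k$ are distinct.
So every term of \eqref{eq:log} has weight at least
\[
 r+\sum_{n=0}^{h-1}(p^{n-h}-1)=r-h+\frac{1-p^{-h}}{p-1}=-\mu,
\]
and this value is $w(\lambda)$.
The claim follows.

\textbf{Step 3}.
By Step~2, every monomial of $x^i\lambda^{-d}U^k$ has $w\ge\mu d$.
Taking the coefficient of $x^0$, we see that each monomial $c\,v_1^{a_1}v_2^{a_2}\dotsm$ of $T_{i,k}$ satisfies
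\[
 \nu(c)+a_1\epsilon\ge\nu((d-1)!)+\mu d\ge s.
\]
Thus $\nu(c)\ge s$ whenever $a_1<0$.
By \eqref{eq:tail} there is $k_0$ such that all coefficients of $T_{i,k}$ have valuation at least $s$ for $k>k_0$.
Let $P_i$ be the sum of those monomials of $\sum_{k\le k_0}T_{i,k}$ for which $a_1\ge0$.
Then $P_i\in\BP_{2(d-i)}\otimes\Q$.
An ordinary $f$ sends every discarded monomial into $p^s\calO$, and the proposition follows from \eqref{eq:residue}.
\end{proof}

For degree reasons $P_i=0$ when $i>d$.
Put $P:=\sum_iP_i\beta_i\in\BP_{2d}(\CP^\infty)\otimes\Q$.
Proposition~\ref{prop:approx} gives
\begin{equation}\label{eq:approx}
 c_f(z)\equiv\pair{z}{P}_f\pmod{p^s\calO}
\end{equation}
for all ordinary $f$ and all $z\in x\calO[[x]]$.

\begin{proposition}\label{prop:primitive}
The class $a_h$ of $p^{-s}P$ in $\BP_{2d}(\CP^\infty)\otimes\Z/p^\infty$ is primitive.
For $j\in\Z$ we have, in $\Z/p^\infty$,
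\begin{equation}\label{eq:value}
 \pair{E^j-1}{a_h}_{f_0}=
 \begin{cases}
  p^{h-s}j^d & p^h\mid j,\\
  0 & \text{otherwise}.
 \end{cases}
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:coaction}, $\psi(P)-1\otimes P=\sum_{j=1}^dQ_j\otimes\beta_j$, where
\[
 Q_j:=\sum_i\eta_L(P_i)\,[x^i]\,g(x)^j-\eta_R(P_j)\in\BP_*\BP\otimes\Q.
\]
Let $\varphi\colon\BP_*\BP\to\calO$ be a ring homomorphism with $\varphi(v_1)$ a unit.
Then $f:=\varphi\eta_L$ and $f':=\varphi\eta_R$ are both ordinary, and $\theta:=\varphi(g)$ satisfies $\ell_{f'}\circ\theta=\ell_f$ by \eqref{eq:iso}.
By \eqref{eq:approx} and Lemma~\ref{lem:invariance}(i),
\[
 \varphi(Q_j)=\pair{\theta^j}{P}_f-\pair{x^j}{P}_{f'}\equiv c_f(\theta^j)-c_{f'}(x^j)=0\pmod{p^s\calO}.
\]
Now $Q_j$ is a polynomial over $\Q$ in finitely many of the $v_n$ and $t_n$.
Suppose it is non-zero, and let $b$ be the least valuation of its coefficients.
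The reduction of $v_1p^{-b}Q_j$ modulo $p$ is a non-zero polynomial, so it takes a non-zero value at some point over the infinite residue field of $\calO$.
A lift of this point is a homomorphism $\varphi$ as above with $\nu(\varphi(Q_j))=b$.
Hence $b\ge s$.
Thus $Q_j\in p^s\BP_*\BP$ for all $j$, and $a_h$ is primitive.

Formula \eqref{eq:value} follows from \eqref{eq:approx} and Lemma~\ref{lem:invariance}(ii).
\end{proof}

\subsection{Realization of primitive classes}

\begin{proposition}\label{prop:realize}
There is a positive integer $N$, depending only on $p$ and $d$, with $\nu(N)\le3m(2d)$ and the following property.
For every primitive $a\in\BP_{2d}(\CP^\infty)\otimes\Z/p^\infty$ there exists $\gamma\in\pi^s_{2d}(\CP^\infty;\Z/p^\infty)$ with $H(\gamma)=Na$.
\end{proposition}

\begin{proof}
Let $Y$ be the smash product of $\Sigma^\infty\CP^\infty$ with the Moore spectrum of $\Z/p^\infty$, and put $Y_n:=I^{\wedge n}\wedge Y$.
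The cofiber sequences
\[
 Y_{n+1}\xrightarrow{\ \iota\wedge1\ }Y_n\to\BP\wedge Y_n
\]
give the Adams--Novikov spectral sequence of $Y$.
The groups
\[
 C^{n,t}:=\pi_t\bigl(\BP\wedge(\Sigma I)^{\wedge n}\wedge\CP^\infty\bigr)
\]
are torsion-free and vanish for odd $t$.
So $E_1^{n,t}=C^{n,t}\otimes\Z/p^\infty$, and $E_2^{0,2d}$ is the group of primitives.

Put $q:=1+p^2$.
Since $\Psi^q$ is unital, it extends to a self-map of the cofiber sequence $I\to\Sph_{(p)}\to\BP$ that is the identity on $\Sph_{(p)}$.
Apply this map to every factor $I$ and $\BP$, and apply the map classifying $L^q$ to the factor $\CP^\infty$.
We obtain an endomorphism $\Phi$ of the exact couple, and so of the spectral sequence.
On the rational homotopy of each of $\BP$, $\Sigma I$ and $\Sigma^\infty\CP^\infty$, our maps act in degree $2i$ as multiplication by $q^i$.
Because $C^{n,2i}$ is torsion-free, $\Phi$ acts as $q^i$ on $E_1^{n,2i}$, and hence on $E_k^{n,2i}$ for all $k\ge1$.

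The differential $d_k\colon E_k^{0,2d}\to E_k^{k,2d+k-1}$ vanishes for even $k$, since its target is zero.
For $k=2i+1$ it commutes with $\Phi$, which is $q^d$ on the source and $q^{d+i}$ on the target.
Thus $(q^i-1)d_{2i+1}=0$ on $E_{2i+1}^{0,2d}$.
Put
\[
 m:=m(2d),\qquad N:=\prod_{i=1}^{m}(q^i-1).
\]
By induction on $i$, the class $(q-1)\dotsm(q^i-1)a$ survives to $E_{2i+2}$.
In particular $Na$ survives to $E_{m+1}$.
This means that the boundary of $Na$ in $\pi_{2d-1}Y_1$ lifts to $Y_{m+1}=I^{\wedge m}\wedge Y_1$.
Since $Y_1$ is connective and $p$-local, Theorem~\ref{thm:HS} shows that this boundary is zero.
So $Na$ comes from $\pi_{2d}Y$.

Finally $\nu(q^i-1)=2+\nu(i)$, and hence $\nu(N)=2m+\nu(m!)\le3m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:primitive} and \ref{prop:realize}, there is $\gamma_h$ with $H(\gamma_h)=Na_h$.
By \eqref{eq:K_pairing} and \eqref{eq:value},
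\begin{equation}\label{eq:gamma}
 \pair{L^j-1}{\gamma_h}=
 \begin{cases}
  Np^{h-s}j^d & p^h\mid j,\\
  0 & \text{otherwise}.
 \end{cases}
\end{equation}
Put $\alpha_h:=\partial\gamma_h$, so that
\[
 e_k(\alpha_h)=\pair{L^{p^k}-1}{\gamma_h}-p^d\pair{L^{p^{k-1}}-1}{\gamma_h}.
\]
For $k<h$ both terms vanish, and for $k>h$ they cancel.
This proves (i).
For $k=h$ we get $e_h(\alpha_h)=Np^{h+hd-s}$.
By \eqref{eq:s_bound}, the order of this element is at least $p^{\kappa_hd-h-\sigma(d)}$ with
\[
 \sigma(d):=3m(2d)+\log_pd+3,
\]
and $\sigma(d)=o(d)$ by Theorem~\ref{thm:HS}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:applications} and \ref{thm:Lie}}\label{s:applications}
\subsection{Mapping class groups, $K(\Sph)$ and pseudoisotopies}
We use Burklund's theorem \cite[Theorem~2.4]{Burklund} that
\begin{equation}\label{eq:Burklund}
 \tors_p(\pi^s_n)=o(n).
\end{equation}
We also use the following consequence of Definition~\ref{def:large}: if $(A_d)$ is large at $p$ and $k(d)=o(d)$, then $(p^{k(d)}A_d)$ is large at $p$.
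In particular, if $A_d=A_d'\oplus A_d''$ with $\tors_p(A_d')=o(d)$, then $(A_d'')$ is large at $p$.

\begin{proof}[Proof of Theorem~\ref{thm:applications}]
Let $\CP^\infty_{-1}$ be the Thom spectrum of $-L$.
There is a cofiber sequence
\[
 C\to\CP^\infty_{-1}\to\Sigma^\infty\CP^\infty,
\]
where $C$ has one cell in each of the dimensions $-2$ and $0$.
For $d\ge2$ the group $\pi_{2d-2}C$ is finite, and $\tors_p(\pi_{2d-2}C)=o(d)$ by \eqref{eq:Burklund}.
Thus the image of the finite group $\pi_{2d-1}\CP^\infty_{-1}$ contains $p^{k(d)}\pi^s_{2d-1}(\CP^\infty)_{(p)}$ for some $k(d)=o(d)$.
By Theorem~\ref{thm:main}, the sequence $\pi_{2d-1}\CP^\infty_{-1}$ is large at $p$.
The first assertion now follows from the equivalence $\Z\times B\Gamma^+_\infty\simeq\Omega^\infty\CP^\infty_{-1}$ of Madsen and Weiss \cite{MW}.

Let $p$ be odd.
After $p$-completion, $\CP^\infty_{-1}$ splits as $\Sph\vee\overline{\CP}{}^\infty_{-1}$.
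Blumberg and Mandell \cite[Theorem~1.2]{BM} show that the $p$-torsion of $\pi_{n-1}\overline{\CP}{}^\infty_{-1}$ is a direct summand of the $p$-torsion of $K_n(\Sph)$.
By \eqref{eq:Burklund} the sequence $\pi_{2d-1}\overline{\CP}{}^\infty_{-1}$ is large at $p$, and hence so is $K_{2d}(\Sph)$.

Finally, Waldhausen's splitting and the stable parametrized $h$-cobordism theorem \cite{WJR} give $K_{2d}(\Sph)\cong\pi^s_{2d}\oplus\pi_{2d-2}\mathcal{P}(*)$.
One more application of \eqref{eq:Burklund} completes the proof.
\end{proof}

\subsection{Compact Lie groups}

\begin{proof}[Proof of Theorem~\ref{thm:Lie}]
The rational homology of $BG$ is concentrated in even degrees, so Definition~\ref{def:e} applies to $BG$.
Choose a circle subgroup of $G$, and let $i\colon\CP^\infty\to BG$ be the induced map.
Choose a faithful complex representation $V$ of $G$, and let $\xi\in\widetilde{KU}{}^0(BG)$ be the class of $V-\dim V$.
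Then $i^*\xi=\sum_n(L^{b_n}-1)$, where the $b_n$ are the non-zero weights of the circle on $V$.
There is at least one such weight.

Put $h:=\nu(b_1)+1$, and let $S$ be the set of $n$ with $\nu(b_n)=h-1$.
By \eqref{eq:gamma}, only the weights with $n\in S$ contribute to $e_\xi(i_*\alpha_h)$, and
\[
 e_\xi(i_*\alpha_h)=\Bigl(\sum_{n\in S}(b_n/p^{h-1})^d\Bigr)e_h(\alpha_h).
\]
Choose $k>\nu(\#S)$ and put $M:=(p-1)p^k$.
If $M$ divides $d$, each term of the sum is congruent to $1$ modulo $p^k$, so the sum has valuation $\nu(\#S)$.
By Theorem~\ref{thm:main} the order of $i_*\alpha_h$ is at least $p^{\kappa_hd-o(d)}$, and any $c$ with $0<c<\kappa_h$ has the required property.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adams}
J.~F. Adams, \emph{On the groups $J(X)$. IV}, Topology \textbf{5} (1966), 21--71.

\bibitem{Araki}
S.~Araki, \emph{Typical formal groups in complex cobordism and $K$-theory}, Lectures in Mathematics, Kyoto University, no.~6, Kinokuniya, Tokyo, 1973.

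\bibitem{BM}
A.~J. Blumberg and M.~A. Mandell, \emph{The homotopy groups of the algebraic $K$-theory of the sphere spectrum}, Geom. Topol. \textbf{23} (2019), 101--134.

\bibitem{Burklund}
R.~Burklund, \emph{How big are the stable homotopy groups of spheres?}, with an appendix joint with A.~Senger, arXiv:2203.00670.

\bibitem{BHS}
R.~Burklund, J.~Hahn, and A.~Senger, \emph{On the boundaries of highly connected, almost closed manifolds}, Acta Math. \textbf{231} (2023), 205--344.

\bibitem{CK}
M.~C. Crabb and K.~Knapp, \emph{Applications of nonconnective $\mathrm{Im}(J)$-theory}, Handbook of algebraic topology, North-Holland, Amsterdam, 1995, 463--503.

\bibitem{DHS}
E.~S. Devinatz, M.~J. Hopkins, and J.~H. Smith, \emph{Nilpotence and stable homotopy theory. I}, Ann. of Math. (2) \textbf{128} (1988), 207--241.

\bibitem{Igusa}
K.~Igusa, \emph{The stability theorem for smooth pseudoisotopies}, $K$-Theory \textbf{2} (1988), 1--355.

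\bibitem{Katz73}
N.~M. Katz, \emph{$p$-adic properties of modular schemes and modular forms}, Modular functions of one variable III, Lecture Notes in Math., vol.~350, Springer, 1973, 69--190.

\bibitem{Katz81}
N.~M. Katz, \emph{Divisibilities, congruences, and Cartier duality}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{28} (1981), 667--678.

\bibitem{Knapp}
K.~Knapp, \emph{Some applications of $K$-theory to framed bordism: $e$-invariant and transfer}, Habilitationsschrift, Bonn, 1979.

\bibitem{Liulevicius}
A.~Liulevicius, \emph{A theorem in homological algebra and stable homotopy of projective spaces}, Trans. Amer. Math. Soc. \textbf{109} (1963), 540--552.

\bibitem{MW}
I.~Madsen and M.~Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. (2) \textbf{165} (2007), 843--941.

\bibitem{Mathew16}
A.~Mathew, \emph{Torsion exponents in stable homotopy and the Hurewicz homomorphism}, Algebr. Geom. Topol. \textbf{16} (2016), 1025--1041.

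\bibitem{Mathew18}
A.~Mathew, \emph{Examples of descent up to nilpotence}, Geometric and topological aspects of the representation theory of finite groups, Springer Proc. Math. Stat., vol.~242, Springer, 2018, 269--311.

\bibitem{Mosher}
R.~E. Mosher, \emph{Some stable homotopy of complex projective space}, Topology \textbf{7} (1968), 179--193.

\bibitem{Ravenel}
D.~C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, 2nd ed., AMS Chelsea, Providence, RI, 2004.

\bibitem{Rognes}
J.~Rognes, \emph{The smooth Whitehead spectrum of a point at odd regular primes}, Geom. Topol. \textbf{7} (2003), 155--184.

\bibitem{WJR}
F.~Waldhausen, B.~Jahren, and J.~Rognes, \emph{Spaces of PL manifolds and categories of simple maps}, Ann. of Math. Stud., vol.~186, Princeton Univ. Press, 2013.

\bibitem{Wells}
R.~Wells, \emph{Cobordism groups of immersions}, Topology \textbf{5} (1966), 281--294.

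\end{thebibliography}

\end{document}
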